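\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\ii}{\boldsymbol i}
\newcommand{\ve}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\fd}{\mathfrak d}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}

\begin{document}

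\title[Dirac operators on K\"ahler degenerations]{Dirac operators on K\"ahler degenerations: potentials, limits and small eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hodge--de Rham operator on a degenerating family $X_t$ of compact K\"ahler manifolds, in all dimensions and degrees. We first prove that the reciprocals of the positive eigenvalues of the Hodge Laplacian are Lipschitz functions of the K\"ahler potential in the uniform norm, with a sharp universal constant. For a semistable degeneration we then show that the operators converge to a sum of Hodge--de Rham operators on all the strata of the singular fiber. The positive eigenvalues that tend to zero are asymptotic to $2\pi\mu/|\log|t||$, where $\mu$ runs through the positive spectrum of an explicit Laplacian on the first page of Steenbrink's spectral sequence. For projective degenerations with arbitrary singularities we deduce a spectral gap $c/|\log|t||$ in every degree. We also deduce that the whole rescaled spectrum converges for every family of K\"ahler metrics whose rescaled potentials are uniform limits of algebraic ones.
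\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Suppose that $(\cX,\omega)$ is a K\"ahler manifold of dimension $n+1\geq2$, and that $f$ is a proper holomorphic map from $\cX$ onto a disk, with $0$ as its only critical value. Each regular level set $X_t=f^{-1}(t)$ carries the Dirac type operator $D_t=d+d^*$, whose square is the Hodge Laplacian. We set
\[
T:=-\log|t|,
\]
and we denote by $\lambda^m_1\leq\lambda^m_2\leq\cdots$ the \emph{positive} eigenvalues of a Hodge Laplacian on $m$-forms, repeated according to multiplicity.

Cibotaru and Nicolaescu \cite{CN} asked what becomes of the Dirac operators on the level sets of a real Morse function as the level becomes critical. They divided the question into three problems and solved them on a pair of pants. They also pointed to a holomorphic counterpart, the theorem of Seeley and Singer \cite{SS} on curves acquiring a node. We take up the holomorphic question in arbitrary dimension. For $D_t$ the three problems take the following form.

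\medskip
\noindent{\bf Problem 1.} Find a Hilbert space at $t=0$ that accounts for all the forms of bounded energy on $X_t$.

\medskip
\noindent{\bf Problem 2.} Decide whether $D_t$ has a limit in the gap topology, and identify it.

\medskip
The dimension of $\ker D_t$ is constant, so there is no spectral flow. However, eigenvalues may reach zero in the limit.

\medskip
\noindent{\bf Problem 3.} Describe these eigenvalues by finite dimensional data attached to $X_0$.

\medskip
In geometry one usually has to work with a badly singular $X_0$, and with metrics, such as Ricci-flat ones, that do not come from the total space. This leads to one more problem.

\medskip
\noindent{\bf Problem 4.} Control the spectrum when $X_0$ is arbitrary and only the size of the K\"ahler potentials is known.

\medskip
Our approach rests on one inequality, Theorem \ref{th: lip}. For any two cohomologous K\"ahler forms on a compact manifold, and for all $m$ and $j$,
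\begin{equation*}
\Bigl|\frac1{\lambda^m_j(\omega+dd^c\vfi)}-\frac1{\lambda^m_j(\omega)}\Bigr|\leq 2\osc\vfi,\qquad \osc\vfi:=\max\vfi-\min\vfi.
\tag{A}\label{tag: a}
\end{equation*}
It involves no curvature, no derivative of $\vfi$, and no constant depending on the manifold. It allows us to replace a metric by a more convenient one that is not even uniformly quasi-isometric to it.

Assume that the degeneration is \emph{semistable}, i.e., $X_0=\sum Y_i$ is a reduced divisor with simple normal crossings, and set $Y_I=\bigcap_{i\in I}Y_i$. The space of $L^2$ forms on $X_0$ turns out to be too small for Problem 1. We prove in Theorem \ref{th: limit} that, after unitary identifications, $D_t$ converges in the gap topology to
\begin{equation*}
D_0=\bigoplus_{I\neq\emptyset}D_{Y_I}\otimes 1_{\bC^{|I|}},
\tag{B}\label{tag: b}
\end{equation*}
where the degrees on $Y_I$ are raised by $|I|-1$. The kernel of $D_0$ is the first page of Steenbrink's weight spectral sequence. Theorem \ref{th: small} states that the positive eigenvalues tending to zero satisfy
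\begin{equation*}
\lambda^m_j(X_t)\sim\frac{2\pi\mu^m_j}{T},
\tag{C}\label{tag: c}
\end{equation*}
where the $\mu^m_j$ are the positive eigenvalues of a Laplacian built from restriction and Gysin maps.

Finally, (\ref{tag: a}) lets us use semistable reduction, although this operation changes the metric. For \emph{any} projective degeneration and \emph{any} K\"ahler forms $\omega_t=\omega_{FS}+dd^c\vfi_t$ on its smooth fibers, Theorem \ref{th: general} gives
\begin{equation*}
\frac1{\lambda^m_1(\omega_t)}\leq CT+2\osc\vfi_t.
\tag{D}\label{tag: d}
\end{equation*}
Moreover, all the numbers $T\lambda^m_j(\omega_t)$ converge in $(0,\infty]$ as soon as $\vfi_t/T$ can be uniformly approximated by algebraic potentials. Combined with an estimate of Li \cite{Li1}, (\ref{tag: d}) gives a uniform spectral gap in every degree for Calabi--Yau metrics collapsing in a large complex structure limit. When $X_0$ is not semistable we determine the spectrum only at the scale $1/T$, and we do not prove an analog of (\ref{tag: b}).

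Earlier results concern mainly functions, curves, or special forms. For functions, Gromov \cite{Gr} obtained lower bounds that are polynomial in $|t|$, and Yoshikawa \cite{Y} proved that the spectrum converges. The logarithmic rate on degenerating curves is studied by Dai and Yoshikawa \cite{DY}; see also \cite{Cao}. Bei \cite{Bei} proved spectral convergence on the canonical bundle for degenerating Hermitian metrics. Guo, Phong, Song and Sturm \cite{GPSS} obtained eigenvalue bounds for functions without curvature hypotheses, assuming control of the volume form. To our knowledge (\ref{tag: a}) is new, and so are (\ref{tag: b})--(\ref{tag: d}) for forms of general degree in higher dimensions.

Several ingredients come from elsewhere. The commutator identity behind (\ref{tag: a}) is the one underlying the estimates of Donnelly and Fefferman \cite{DF}; compare \cite[Prop. 2.13]{PaS}. For functions, the first variation of an eigenvalue within a K\"ahler class was computed in \cite{AJK}. Potentials that are quadratic in the logarithms of the defining sections are familiar in the study of degenerations; see e.g.\ \cite{LT}. Thin handles were analyzed by Ann\'e \cite{An}, we use the notion of convergence of Hilbert spaces from \cite{KuS}, and harmonic theory on Steenbrink's complex appears in \cite{GN}.

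The paper is organized as follows. Section \ref{s: 1} treats two models, a thin handle and a simplex. Section \ref{s: 2}, which can be read independently, proves (\ref{tag: a}). In Section \ref{s: 3} we use a small potential to reduce a semistable degeneration to the models, and we prove (\ref{tag: b}). Section \ref{s: 4} proves (\ref{tag: c}), and Section \ref{s: 5} deals with arbitrary singularities.

We end with our conventions. Forms are complex valued, $\ii=\sqrt{-1}$ and $d^c=\ii(\bar\partial-\partial)$. The metric $dx^2+dy^2$ on $\bC$ has K\"ahler form $dx\wedge dy$, and $dd^c\log|z|=2\pi\delta_0$. Unlabeled norms are $L^2$ norms. For an ordered set $J$ and $1$-forms $\xi_j$ we write $\xi_J=\bigwedge_{j\in J}\xi_j$.

\section{A model degeneration}
\label{s: 1}

For large $T$ let $\Sigma_T=(\bR/2T\bZ)\times(\bR/2\pi\bZ)$, with coordinates $(\tau,\theta)$, $|\tau|\leq T$, and metric
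\[
h(\tau)(d\tau^2+d\theta^2),\qquad h(\tau)=\chi_0(\tau/T)\cosh^{-2}\tau+T^{-2}.
\]
Here $\chi_0\geq 0$ is smooth, supported in $(-1,1)$, and equal to $1$ near $0$. Thus $h$ is uniformly comparable to $e^{-2|\tau|}+T^{-2}$, and $\Sigma_T$ is a sphere with a thin handle. We set $x=\tau/T$ and $dy=d\theta/T$.

A family of forms on $\Sigma_T$ is called \emph{simple} if it is of one of two kinds:
\begin{itemize}
\item a fixed smooth form with compact support in $\bR_\tau\times S^1$;
\item $T^{1/2}\phi(x)\mu$, where $\phi\in C_c^\infty\bigl((\bR/2\bZ)\setminus\{0\}\bigr)$ and $\mu\in\{1,dx,dy,dx\wedge dy\}$.
\end{itemize}

\begin{lemma}\label{lem: handle}
Given $M,\delta>0$, there is a finite set of finite sums of simple families with the following property. For large $T$, every form $u$ on $\Sigma_T$ with $\|u\|+\|du\|+\|d^*u\|\leq M$ is within $\delta$ of a member of this set. In particular, the number of eigenvalues of the Hodge Laplacian in a bounded interval stays bounded as $T\to\infty$.
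\end{lemma}

\begin{proof}
Write $u=u^0+u^1$, where $u^0$ is the average of $u$ over $\theta$. Both terms, and their homogeneous components, satisfy the same bound as $u$. Let $R$ be large and $\kappa>0$ small.

On the Fourier mode $e^{\ii l\theta}$, $l\neq0$, let $K$ be contraction with $\partial_\theta$ divided by $\ii l$. Then $u^1=dKu^1+Kdu^1$, and $K$ has norm at most $\sqrt{h(\tau)}$ on each circle. Choose a cutoff $\chi(\tau)$ that vanishes for $|\tau|\leq R$, equals $1$ for $|\tau|\geq2R$, and satisfies $|\chi'|\leq2/R$. Since $|d\chi|=|\chi'|/\sqrt h$,
\[
\|\chi u^1\|^2=\langle Ku^1,d^*(\chi^2u^1)\rangle+\langle Kdu^1,\chi^2u^1\rangle\leq C(e^{-R}+T^{-1}+R^{-1}).
\]

Next we bound the mass of $u^0$ on $\{2R\leq|\tau|\leq\kappa T\}$. If $u^0=g(\tau)$ is a function, then $\int(h|g|^2+|g'|^2)d\tau\leq C$. Hence $|g|^2\leq C(1+|\tau|)$, and the mass is $O(Re^{-4R}+\kappa^2)$. The Hodge star gives the same bound for $2$-forms. If $g$ is either coefficient of a $1$-form in the basis $d\tau,d\theta$, then $\int(|g|^2+h^{-1}|g'|^2)d\tau\leq C$. There is thus a point $\tau'\in[T/2,T]$ with $|g(\tau')|^2\leq C/T$, and for $0\leq\tau\leq T/2$,
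\[
|g(\tau)|^2\leq \frac CT+C\int_\tau^{\tau'}h\leq C\bigl(e^{-2\tau}+T^{-1}\bigr).
\]
The same argument works for $\tau\leq 0$, so the mass is $O(e^{-4R}+\kappa)$.

Fix $R$ and $\kappa$ so that these errors are small. Near $\{|\tau|\leq2R\}$ the metrics converge smoothly, so by ellipticity the restrictions of the forms $u$ lie in a fixed compact subset of $L^2$. On $\{|\tau|\geq\kappa T\}$ write $u^0=T^{1/2}\sum_\mu\phi_\mu(x)\mu$. The integral bounds above show that the $\phi_\mu$ are bounded in the Sobolev space $H^1(dx)$, so they too lie in a fixed compact subset of $L^2$. It remains to choose finite nets in these compact sets. The last assertion follows because distinct orthonormal vectors are at distance $\sqrt2$.
\end{proof}

Let $P_T=\Sigma_T^\ell\times N$, where $N$ is a fixed flat torus. A simple family on $P_T$ is a wedge product of simple families on the factors $\Sigma_T$ with a fixed smooth form on $N$. The next statement does not involve $d^*$, so it is insensitive to uniform quasi-isometries.

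\begin{corollary}\label{cor: divcurl}
Let $T\to\infty$ along a sequence. Suppose that $\alpha_T,\beta_T,d\alpha_T,d\beta_T$ are bounded in $L^2(P_T)$, and that $\int e_T\wedge\beta_T\to0$ for every simple family $e_T$. Then $\int\alpha_T\wedge\beta_T\to0$.
\end{corollary}

\begin{proof}
Let $\Pi$ be the spectral projection of the Hodge Laplacian onto $[0,M^2]$, and let $G$ be the Green operator. Then
\[
\alpha_T=\Pi\alpha_T+d\gamma+\gamma',\qquad \gamma=d^*G(1-\Pi)\alpha_T,\quad\gamma'=d^*G(1-\Pi)d\alpha_T,
\]
with $\|\gamma\|+\|\gamma'\|\leq C/M$. By Stokes' theorem the last two terms contribute $O(1/M)$ to the integral. The form $\Pi\alpha_T$ is a combination, with bounded coefficients, of a bounded number of products of normalized eigenforms of the factors. By Lemma \ref{lem: handle} and the hypothesis, its contribution tends to zero. Now let $M\to\infty$.
\end{proof}

The second model describes what is left of several handles in the limit. Let $I=\{i_0<\dots<i_k\}$ and
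\[
\sigma_I=\Bigl\{x\in[0,\infty)^I;\ \sum x_i=1\Bigr\},\qquad \bT_I=\Bigl\{y\in(\bR/2\pi\bZ)^I;\ \sum y_i=0\Bigr\}.
\]
We give $\sigma_I\times\bT_I$ the metric $\ve\sum(dx_i^2+dy_i^2)$ and the complex orientation, and we consider only $\bT_I$-invariant forms. Let $F_i$ be the facet $\{x_i=0\}$. Let $\cC_I$ be the span of the forms $\alpha\wedge dy_J$, where $J\subset I$ and $\alpha$ is a smooth form on $\sigma_I$ that vanishes near $F_i$ for every $i\notin J$.

With two auxiliary parameters $s,s'$ we set $\xi_i=s\,dx_i+s'dy_i$. Since $\sum\xi_i=0$, the form
\begin{equation}\label{eq: b}
b_I:=(-1)^l\xi_{I\setminus i_l}=\sum_{p+q=k}s^p(s')^q\,b_I^{p,q}
\end{equation}
does not depend on $l$.

\begin{proposition}\label{prop: simplex}
Let $Y$ be a closed oriented Riemannian manifold and $Z\subset Y$ a finite union of closed submanifolds of codimension two. Let $d_0$ be the closure of $d$ on $\cC_I\otimes\Omega_c(Y\setminus Z)$, in the space of invariant $L^2$ forms on $\sigma_I\times\bT_I\times Y$.

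\noindent(a) Suppose that $u,v\in L^2$ satisfy $\int v\wedge\Phi+(-1)^{\deg u}\int u\wedge d\Phi=0$ for all $\Phi\in\cC_I\otimes\Omega_c(Y\setminus Z)$. Then $u\in\Dom d_0$ and $d_0u=v$.

\noindent(b) If $Y$ is a point, then $\ker(d_0+d_0^*)$ has the orthonormal basis
\[
e_I^{p,q}=(p!\,q!)^{1/2}(2\pi)^{-k/2}\,b_I^{p,q},\qquad p+q=k.
\]
The rest of the spectrum of $(d_0+d_0^*)^2$ lies in $[c/\ve,\infty)$, where $c=c(k)>0$.
\end{proposition}

\begin{proof}
(a) Logarithmic cutoffs around $Z$ have differentials that tend to zero in $L^2$. We may therefore replace $\Omega_c(Y\setminus Z)$ by $\Omega(Y)$. Label $I=\{0,\dots,k\}$. By a partition of unity we may assume that $u$ has compact support in $\{x_0>0\}$. Eliminate $x_0$ and $y_0$, and write $u=\sum u_J\wedge dy_J$ with $J\subset\{1,\dots,k\}$.

The hypothesis says that the extension of $u_J$ by zero to the set $\{x_i>0\text{ for }i\in J\}\subset\bR^k$ has its differential in $L^2$. Translate this extension slightly, in the positive $x_i$ direction for $i\notin J$ and in the negative direction for $i\in J$. Then mollify in $x$ and apply a spectral projection of $Y$ of finite rank. The resulting forms lie in $\cC_I\otimes\Omega(Y)$ and approximate $u$ in the graph norm.

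(b) Let $\mathcal T^q$ be the part of the complex $\Dom d_0$ of degree $q$ in the $dy_i$, graded by the degree in the $dx_i$. Let $\mathcal D_J$ be the graph closure of the smooth forms on $\sigma_I$ vanishing near $\bigcup_{i\notin J}F_i$. By the $L^2$ de Rham theorem with partial boundary conditions \cite{GMM}, the cohomology of $\mathcal D_J$ is $H^*(\sigma_I,\bigcup_{i\notin J}F_i)$. It vanishes if $J\neq\emptyset,I$, because the union of facets is then contractible. For $1\leq q\leq k$ consider
\[
0\to\mathcal T^{q-1}\to\bigoplus_{|J|=q}\mathcal D_J\,dy_J\to\mathcal T^q\to0.
\]
In the middle term the $dy_i$ are independent symbols, and the first map is multiplication by $\sum dy_i$. Over $\{x_0>0\}$ the change of basis to $\sum dy_i,dy_1,\dots,dy_k$ shows that the sequence is split exact. By a partition of unity it is exact globally. Hence
\[
H^p(\mathcal T^q)\cong H^{p+1}(\mathcal T^{q-1})\cong\cdots\cong H^{p+q}(\sigma_I,\partial\sigma_I).
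\]
The total cohomology has dimension $k+1$. In particular $d_0$ has closed range, and the bound $c/\ve$ follows by scaling.

On $\{x_0>0\}$, each monomial of $\xi_1\wedge\dots\wedge\xi_k$ contains $dx_i$ whenever it does not contain $dy_i$. Cutting it off in these variables $x_i$ creates no differential. Thus $b_I^{p,q}\in\ker d_0$. Applying one linear change of coordinates to both $x$ and $y$, we can make the metric standard. We then see that $*b_I^{p,q}=\pm b_I^{q,p}$ and
\[
|b_I^{p,q}|^2\,d{\rm vol}=\binom kp\,dx_1\cdots dx_k\,dy_1\cdots dy_k .
\]
Stokes' formula has no boundary terms on $\cC_I\times\cC_I$, because near $F_i$ either one of the two forms vanishes or both contain $dy_i$. Hence $b_I^{p,q}\in\ker d_0^*$. The displayed formula gives $\|b_I^{p,q}\|^2=(2\pi)^k/(p!\,q!)$.
\end{proof}

\section{Changing the K\"ahler potential}
\label{s: 2}

Let $(X,\omega)$ be a compact K\"ahler manifold and $\vfi$ a smooth real function. We denote by $\Lambda$ the adjoint of $\omega\wedge$, and by $\mathsf C$ the Weil operator, which is $\ii^{p-q}$ on forms of type $(p,q)$. It is unitary, it commutes with the Hodge Laplacian $\Delta$, and $d^c=\mathsf C^{-1}d\,\mathsf C$. For a smooth form $u$ we set
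\begin{equation}\label{eq: B}
B(u)=\int_X\vfi\,\Bigl(\re\langle d^*du-dd^*u,u\rangle-|du|^2+|d^*u|^2\Bigr)\,d{\rm vol}.
\end{equation}

\begin{lemma}\label{lem: var}
(a) For a fixed smooth form $u$,
\[
\frac d{ds}\Big|_{s=0}\|u\|^2_{\omega+s\,dd^c\vfi}=-B(u)-B(\mathsf Cu).
\]
(b) If $\Delta u=\lambda u$ with $\lambda>0$ and $\|u\|=1$, then $|B(u)|\leq\lambda\osc\vfi$.
\end{lemma}

\begin{proof}
(a) At a point, write $\omega=\sum dx_j\wedge dy_j$ and $dd^c\vfi=\sum\beta_j\,dx_j\wedge dy_j$. Consider a monomial containing $m_j$ of the two factors $dx_j,dy_j$. Its density $|u|^2d{\rm vol}$ has logarithmic derivative $\sum\beta_j(1-m_j)$, and this is also its eigenvalue under $[\Lambda,dd^c\vfi\wedge]$. The derivative we want is therefore $\langle[\Lambda,dd^c\vfi\wedge]u,u\rangle$.

Put $e=d\vfi\wedge$ and $e^c=d^c\vfi\wedge=\mathsf C^{-1}e\,\mathsf C$, and denote anticommutators by braces. The K\"ahler identities give $[d,\Lambda]=(d^c)^*$ and $[e^c,\Lambda]=e^*$. Since $dd^c\vfi\wedge=\{d,e^c\}$, we obtain
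\[
[dd^c\vfi\wedge,\Lambda]=\{d,e^*\}+\{(d^c)^*,e^c\}=\{d,e^*\}+\mathsf C^{-1}\{d,e^*\}^*\,\mathsf C .
\]
Finally, $eu=d(\vfi u)-\vfi\,du$ and $e^*u=\vfi\,d^*u-d^*(\vfi u)$, so that
\[
\re\langle\{d,e^*\}u,u\rangle=\re\langle du,eu\rangle+\re\langle e^*u,d^*u\rangle=B(u).
\]

(b) Write $u=u_1+u_2$ with $u_1$ coexact and $u_2$ exact. Then
\[
B(u)=\int\vfi\,\bigl(\lambda|u_1|^2+|d^*u_2|^2\bigr)-\int\vfi\,\bigl(\lambda|u_2|^2+|du_1|^2\bigr).
\]
Both densities are nonnegative and have total mass $\lambda$.
\end{proof}

\begin{theorem}\label{th: lip}
If $\omega$ and $\omega+dd^c\vfi$ are K\"ahler forms on a compact manifold, then (\ref{tag: a}) holds for all $m$ and $j$.
\end{theorem}

\begin{proof}
The forms $\omega_s=\omega+s\,dd^c\vfi$ are K\"ahler for $s$ near $[0,1]$. After the usual pointwise identification of the $L^2$ spaces, their Laplacians form an analytic selfadjoint family with compact resolvent. By \cite[Thm. VII.3.9]{K}, the eigenvalues and a complete set of eigenforms can be arranged in analytic branches. The kernel has constant dimension, so each branch of eigenvalues is either identically zero or everywhere positive.

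Consider a positive branch $\lambda(s)$. Applying $d^*d$ or $d^*$ to its eigenform, we obtain a coexact eigenform $u(s)$ with the same eigenvalue, which is nonzero outside a discrete set of parameters. Fix a parameter outside this set, normalize so that $\|u\|=1$ there, and put $v=\lambda^{-1/2}du$.

We differentiate $\lambda=\|du\|^2/\|u\|^2$. The terms containing $\dot u$ cancel, because $d^*du=\lambda u$. Lemma \ref{lem: var}(a) then gives
\[
\dot\lambda/\lambda=B(u)+B(\mathsf Cu)-B(v)-B(\mathsf Cv).
\]
By (\ref{eq: B}) we have $B(u)=\lambda\int\vfi(|u|^2-|v|^2)=B(v)$. Therefore
\begin{equation}\label{eq: first}
\frac d{ds}\frac1\lambda=\frac{B(\mathsf Cv)-B(\mathsf Cu)}{\lambda}.
\end{equation}
By Lemma \ref{lem: var}(b), this is at most $2\osc\vfi$ in absolute value. Each reciprocal thus moves by at most $2\osc\vfi$ between $s=0$ and $s=1$, and so does the $j$-th largest of them.
\end{proof}

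The constant $2$ cannot be lowered; see Remark \ref{rem: sharp}. The theorem already has consequences on a fixed manifold.

\begin{corollary}
Fix $(X,\omega)$ of dimension $n$, and numbers $p>1$, $A>0$. There are constants $c_j>0$ with $c_j\to\infty$ such that $\lambda^m_j(\omega')\geq c_j$ for all $m$ and all K\"ahler forms $\omega'\in[\omega]$ with $\|(\omega')^n/\omega^n\|_{L^p}\leq A$.
\end{corollary}

\begin{proof}
By Ko\l odziej's theorem \cite{Ko}, the normalized potentials of these forms are bounded in a H\"older space. For each $\delta>0$, finitely many of them form a $\delta$-net in the uniform norm. By Theorem \ref{th: lip}, the numbers $1/\lambda^m_j(\omega')$ are uniformly bounded and tend to zero uniformly as $j\to\infty$.
\end{proof}

\section{Hodge--de Rham operators on semistable degenerations}
\label{s: 3}

In this section and the next, $X_0=\sum_{i\in\mathcal I}Y_i$ is a reduced divisor with simple normal crossings, and $\mathcal I$ is ordered. The letter $I$ denotes a nonempty subset of $\mathcal I$ with $Y_I\neq\emptyset$, and $k=|I|-1$. Each $Y_I$ carries the metric induced by $\omega$.

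Choose Hermitian metrics on the bundles $\mathcal O(Y_i)$ such that the product of the norms of the canonical sections is $|f|$. Let $\tau_i$ be minus the logarithm of the $i$-th norm. The form $dd^c\tau_i$ extends smoothly across $Y_i$. On $X_t$ we set
\[
x_i=\tau_i/T,\qquad\eta_i=d^cx_i .
\]
Then $\sum x_i=1$, $\sum\eta_i=0$ and $x_i\geq-C/T$. For $\ve>0$ and small $t$, define the K\"ahler form
\begin{equation}\label{eq: aux}
\omega^\ve_t=\omega+\frac\ve2\,dd^c\sum_i x_i^2=\omega+\ve\sum_i dx_i\wedge\eta_i+O(1/T).
\end{equation}
Its potential has oscillation at most $\ve$, so Theorem \ref{th: lip} gives
\begin{equation}\label{eq: compare}
\bigl|1/\lambda^m_j(X_t,\omega)-1/\lambda^m_j(X_t,\omega_t^\ve)\bigr|\leq2\ve .
\end{equation}
We fix $\ve$, allow constants to depend on it, and measure all norms on $X_t$ with $\omega^\ve_t$. The forms $dx_i$ and $\eta_i$, and all smooth forms on $\cX$, are then uniformly bounded pointwise.

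Cover $X_0$ by finitely many small coordinate polydisks in which $f=z_0\cdots z_\ell$. In one of them, label the components that meet it by $0,\dots,\ell$. The functions $\tau_j+\log|z_j|$ are smooth. Hence $x_j,dx_j,\eta_j$ differ by $O(1/T)$ from $x,dx,dy$ of Section \ref{s: 1}, taken in the variable $\tau+\ii\theta=-\log z_j$.

On the part of $X_t$ where $x_0\geq c>0$, use $z_1,\dots,z_n$ as coordinates. There $|z_0|=O(e^{-cT})$ and $dz_0/z_0=-\sum_{j=1}^\ell dz_j/z_j$. So the metric is uniformly equivalent to
\[
\sum_{j=1}^\ell\bigl(|z_j|^2+T^{-2}\bigr)\Bigl|\frac{dz_j}{z_j}\Bigr|^2+\sum_{j>\ell}|dz_j|^2 .
\]
This region therefore embeds in $P_T$, with uniformly bounded distortion of the metric tensor. We call it a \emph{product chart}. At each point of $X_t$ some $x_i$ exceeds $1/(n+2)$. Hence there are finitely many smooth functions $\psi(z,x)$, independent of $t$ and each supported in a product chart, whose squares add up to $1$ on $X_t$. Their differentials are uniformly bounded.

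We now define the limit Hilbert space. Let $\cH_I$ be the space of invariant $L^2$ forms on $\sigma_I\times\bT_I\times Y_I$, and let $\cH=\bigoplus_I\cH_I$. Put
\[
\cN_I=\bigl\{(z,x)\in\cX\times\bR^{\mathcal I};\ x_i>0\text{ for }i\in I,\ \ z\notin Y_j\text{ for }j\notin I\bigr\}.
\]

\begin{definition}
An \emph{elementary family} is a family of forms on $X_t$ of the type
\[
E_t=T^{k/2}\phi(z,x)\,dx_K\wedge\eta_J\wedge a,
\]
where $K,J\subset I$, $\phi\in C_c(\cN_I)$, and $a$ is a smooth form on $\cX$. Its \emph{limit} is the form $E_0=\phi\,dx_K\wedge dy_J\wedge a|_{Y_I}\in\cH_I$.
\end{definition}

On the support of $E_t$ the coordinates $z_i$, $i\in I$, are exponentially small in $T$, while $x_j,dx_j,\eta_j$ are $O(1/T)$ for $j\notin I$. By (\ref{eq: aux}), the metric there is $1+o(1)$ times the sum of $\ve\sum_{i\in I}(dx_i^2+\eta_i^2)$ and the metric of $Y_I$. Each of the $k$ angular variables contributes a factor $2\pi/T$ to an integral. Families attached to different sets $I$ eventually have disjoint supports. Hence, for any two elementary families,
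\begin{equation}\label{eq: field}
\langle E_t,E'_t\rangle\to\langle E_0,E'_0\rangle,\qquad\int E_t\wedge E'_t\to\int E_0\wedge E'_0 .
\end{equation}
The limits $E_0$ span a dense subspace of $\cH$.

Along a sequence $t\to0$, we write $u_t\wto u$ if $\|u_t\|$ is bounded and $\langle u_t,E_t\rangle\to\langle u,E_0\rangle$ for all elementary families. We write $u_t\to u$ if in addition $\|u_t\|\to\|u\|$. Equivalently, $u_t$ and $u$ can be approximated arbitrarily well by a sum of elementary families and its limit. As in a fixed Hilbert space, bounded sequences have weakly convergent subsequences, and inner products converge when one factor converges weakly and the other strongly. Every $u\in\cH$ is a strong limit. By (\ref{eq: field}), the Hodge star preserves both kinds of convergence.

Let $d_0$ be the sum over $I$ of the operators of Proposition \ref{prop: simplex}, with $Y=Y_I$ and $Z=Y_I\cap\bigcup_{j\notin I}Y_j$. Let $\cC$ be the sum of their defining cores, and set $D_0^\ve=d_0+d_0^*$. We denote by $D^\ve_t$ the Hodge--de Rham operator of $\omega^\ve_t$.

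\begin{lemma}\label{lem: recover}
For each $\Phi\in\cC$ there are smooth forms $\Phi_t$ with $\Phi_t\to\Phi$ and $d\Phi_t\to d\Phi$.
\end{lemma}

\begin{proof}
By a partition of unity on $\sigma_I$, and after labeling one element of $I$ by $0$, we may assume that $\Phi=\phi(x)\,dx_K\wedge dy_J\wedge a$ with $K,J\subset I\setminus0$. Here $\phi$ is supported where $x_i\geq c$ for all $i\in I\setminus J$. Extend $a$ smoothly, with compact support in $\cX\setminus\bigcup_{j\notin I}Y_j$, and set
\[
\Phi_t=T^{k/2}\phi(x)\,dx_K\wedge\eta_J\wedge a .
\]
Its support is covered by product charts in which $z_0$ is eliminated and which meet only components $Y_i$ with $i\in I$. Pointwise we have $|\Phi_t|^2\leq C\prod_{i\in I\setminus0}w_i$, where
\[
w_i=T|\eta_i|^2\quad(i\in J),\qquad w_i=T\,\mathbf 1_{\{x_i\geq c\}}\quad(i\notin J).
\]
If $Y_i$ misses the chart, then $w_i=O(1/T)$. Otherwise $w_i$ is bounded by a function of $z_i$ alone. The integral of this function over the $i$-th factor is $O(1)$, and for small $\delta$ its integral over $\{x_i\leq\delta\}$ is $O(\delta+1/T)$. Cutting $\Phi_t$ off where some $x_i$, $i\in I$, is below $\delta$ therefore changes it by $O(\delta^{1/2})+o(1)$. What remains is an elementary family. Thus $\Phi_t\to\Phi$.

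The terms of $d\Phi_t$ in which $\phi$ or $a$ is differentiated are of the same type, and their sum converges to $d\Phi$. In the other terms some $\eta_i$ is replaced by $d\eta_i=O(1/T)$. The corresponding $w_i$ is then $O(1/T)$, so these terms tend to zero.
\end{proof}

\begin{lemma}\label{lem: compact}
If $u_t\wto0$ and $\|D^\ve_tu_t\|$ is bounded, then $\|u_t\|\to0$.
\end{lem}

\begin{proof}
We may assume that $u_t$ is homogeneous. Then $\|u_t\|^2$ is a finite sum of integrals $\int\psi u_t\wedge\psi\,{*\bar u_t}$, with $\psi$ supported in a product chart. Both factors, extended by zero to $P_T$, are bounded in $L^2$ together with their differentials.

Let $e_T$ be a simple family on $P_T$. Let $I$ consist of $0$ and the indices of the factors of $e_T$ that are of the second kind. Then $\psi e_T$ is an elementary family attached to $I$, up to an error that tends to zero in $L^2$. Hence $\int e_T\wedge\psi\,{*\bar u_t}\to0$, and Corollary \ref{cor: divcurl} applies.
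\end{proof}

\begin{proposition}\label{prop: conv}
The operator $D^\ve_0$ has discrete spectrum, and the eigenvalues of $(D^\ve_t)^2$ converge to those of $(D_0^\ve)^2$, with multiplicity and in each degree. Suppose that $\pm M$ are not eigenvalues of $D_0^\ve$, and let $\Pi_t,\Pi_0$ be the spectral projections onto $[-M,M]$. Then $g_t\to g$ implies $\Pi_tg_t\to\Pi_0g$.
\end{proposition}

\begin{proof}
Let $g_t\to g$ and $u_t=(D_t^\ve+\ii)^{-1}g_t$. Then $u_t$, $du_t$ and $d^*u_t$ are bounded, and along a subsequence they have weak limits $u,v,w$. Apply Stokes' theorem to $u_t\wedge\Phi_t$ and pass to the limit using Lemma \ref{lem: recover}. Proposition \ref{prop: simplex}(a) then gives $d_0u=v$. Passing to the limit in $\langle u_t,d\Phi_t\rangle=\langle d^*u_t,\Phi_t\rangle$ gives $d_0^*u=w$. Hence $u=(D_0^\ve+\ii)^{-1}g$. The convergence is strong, since $\|u_t\|^2=|{\rm Im}\langle g_t,u_t\rangle|$.

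The same holds with $-\ii$ in place of $\ii$. By the Stone--Weierstrass theorem, $F(D^\ve_t)g_t\to F(D_0^\ve)g$ for all $F\in C_0(\bR)$. By duality, the analogous statement holds for weak convergence. If $F$ has compact support and $g_t\wto0$, then Lemma \ref{lem: compact} shows that $\|F(D_t^\ve)g_t\|\to0$. A diagonal argument now shows that $F(D_0^\ve)$ maps weakly null sequences to strongly null ones. So the spectrum of $D_0^\ve$ is discrete.

It also follows that normalized eigenforms with convergent eigenvalues have nonzero weak limits, and that these limits are eigenforms of $D_0^\ve$. Thus $D^\ve_t$ eventually has no spectrum near $\pm M$, and $\Pi_tg_t\to\Pi_0g$. In particular, an orthonormal basis of the range of $\Pi_0$ is the strong limit of vectors in the range of $\Pi_t$. These vectors eventually span that range. Otherwise, unit vectors in the range orthogonal to them would be weakly null, contradicting Lemma \ref{lem: compact}. The projections preserve degrees, so their ranks eventually agree in each degree.
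\end{proof}

We return to the original metric. Let $D_0$ be the operator (\ref{tag: b}). Its space of degree $m$ contains $k+1$ copies of $L^2\Omega^{m-k}(Y_I)$ for each $I$.

\begin{theorem}\label{th: limit}
Let $\nu^m_1(t)\leq\nu^m_2(t)\leq\cdots$ be all the eigenvalues, including zero, of the Hodge Laplacian of $(X_t,\omega)$ in degree $m$. Let $\nu^m_j(0)$ be those of $D_0^2$. Then $\nu^m_j(t)\to\nu^m_j(0)$ as $t\to0$, for all $m$ and $j$. Consequently there are unitary maps $U_t$ such that $U_tD_tU_t^{-1}\to D_0$ in the gap topology.
\end{theorem}

\begin{proof}
On $\cH_I$ the complex $d_0$ is the tensor product of the simplex complex with the de Rham complex of $Y_I$. By Proposition \ref{prop: simplex}(b), the operators $(D_0^\ve)^2$ and $D_0^2$ have the same eigenvalues below $c/\ve$, with multiplicity and in each degree.

The Laplacians of $\omega$ and $\omega^\ve_t$ have kernels of equal dimension. By (\ref{eq: compare}), their numbers $(1+\nu^m_j)^{-1}$ differ by at most $2\ve$. Apply Proposition \ref{prop: conv} and then let $\ve\to0$. This proves the first claim.

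The nonzero spectra of $D_t$ and $D_0$ are symmetric about the origin. So we can define $U_t$ by matching orthonormal eigenforms with eigenvalues in $[-M(t),M(t)]$, where $M(t)\to\infty$ sufficiently slowly and avoids the spectrum of $D_0$. The resolvents then converge in norm.
\end{proof}

For a nodal curve, $D_0$ is the operator of the normalization plus two zero modes for each node. For a degenerating surface, each double curve already contributes two copies of its entire spectrum.

\section{The Steenbrink complex}
\label{s: 4}

Using the forms $e_I^{p,q}\wedge a$ with $a$ harmonic, we identify $\ker D_0^\ve$ isometrically with
\[
\cA=\bigoplus_m\cA^m,\qquad\cA^m=\bigoplus_{p,q\geq0}\ \bigoplus_{|I|=p+q+1}H^{m-p-q}(Y_I;\bC).
\]
The cohomology groups carry the $L^2$ metrics of harmonic forms. Write $\epsilon(i,I)=(-1)^l$ if $i=i_l$ in $I=\{i_0<\dots<i_k\}$. We define two maps of degree one on $\cA$.
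\begin{itemize}
\item The map $\rho$ sends the summand $(p,q,I)$ to the summands $(p+1,q,I\cup j)$, by $\epsilon(j,I\cup j)$ times restriction.
\item The map $\gamma$ sends the summand $(p,q,I)$ to the summands $(p,q-1,I\setminus i)$, by $\epsilon(i,I)$ times the Gysin map. It is zero if $q=0$.
\end{itemize}
Up to the usual choices of signs and Tate twists, $(\cA,\rho-\gamma)$ is the first page of the weight spectral sequence that converges to $H^*(X_t;\bC)$. Steenbrink's theorem states that this sequence degenerates at the second page; see \cite{St}, and \cite[Ch. 11]{PeS} for the K\"ahler case. Set
\[
\fd=\sqrt{p+1}\;\rho-\sqrt q\;\gamma\qquad\text{on the summands }(p,q,I).
\]
Rescaling the summands by $(q!/p!)^{1/2}$ conjugates $\fd$ to $\rho-\gamma$. Therefore
\begin{equation}\label{eq: steen}
\dim H^m(\cA,\fd)=\dim H^m(X_t;\bC).
\end{equation}
Let $\mu^m_1\leq\dots\leq\mu^m_{N_m}$ be the positive eigenvalues of $\fd\fd^*+\fd^*\fd$ on $\cA^m$. By (\ref{eq: steen}), the number $N_m$ does not depend on $\omega$.

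\begin{theorem}\label{th: small}
For $1\leq j\leq N_m$ we have $T\lambda^m_j(X_t,\omega)\to2\pi\mu^m_j$. For $j>N_m$, the eigenvalue $\lambda^m_j(X_t,\omega)$ converges to the $(j-N_m)$-th positive eigenvalue of $D_0^2$ in degree $m$.
\end{theorem}

The second assertion follows from Theorem \ref{th: limit} and (\ref{eq: steen}). By (\ref{eq: compare}), it suffices to prove the first one for the metric $\omega_t^\ve$, with $\ve$ fixed. We do so by constructing approximate eigenforms.

Choose cutoff functions $\chi_i$ equal to $1$ near $Y_i$. Take their supports so thin that $\bigcap_{i\in I}{\rm supp}\,\chi_i$ lies in a tubular neighborhood of $Y_I$, for every $I$. Put
\[
\tilde\tau_i=\chi_i\tau_i,\qquad\zeta_i=s\,d\tilde\tau_i+s'd^c\tilde\tau_i,\qquad\Theta_i=dd^c\tilde\tau_i .
\]
The functions $\tilde\tau_i-\tau_i$ are smooth, and $d\zeta_i=s'\Theta_i$. By the Poincar\'e--Lelong formula, $\Theta_i/2\pi$ extends to a smooth Thom form of $Y_i$.

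\begin{lemma}\label{lem: log}
Let $J\subset\mathcal I$ have $r$ elements, let $\phi(x)$ be continuous, and let $a$ be a smooth form on $\cX$. For fixed $s,s'$,
\[
T^{-r/2}\phi\,\zeta_J\wedge a\ \to\ \sum_{I\supset J,\ |I|=r+1}\phi\,\xi_J\wedge a|_{Y_I}\ \in\bigoplus_I\cH_I .
\]
\end{lemma}

\begin{proof}
Work in a product chart, and let $\zeta^0_l$ be the form $s\,d\tau+s'd\theta$ on the $l$-th factor $\Sigma_T$. Modulo bounded forms, each $\zeta_j$ is a constant linear combination of $\zeta_1^0,\dots,\zeta^0_\ell$. On its own factor $\zeta^0_l$ has squared norm $O(T)$, while the area of the factor is $O(1)$. Also $\zeta^0_l\wedge\zeta^0_l=0$. Hence, up to $O(T^{-1/2})$ in $L^2$, the form $T^{-r/2}\zeta_J$ is a combination of the forms $T^{-r/2}\zeta^0_L$ with $|L|=r$.

The squared norm of such a form over $\{x_l\leq\delta\}$, for $l\in L$, is $O(\delta)+o(1)$. The same holds over $\{|z_l|\leq\delta\}$, for $l\in\{1,\dots,\ell\}\setminus L$. Thus, up to an arbitrarily small error, our family is supported in compact subsets of the sets $\cN_I$ with $|I|=r+1$.

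On such a subset, $\zeta_j/T=s\,dx_j+s'\eta_j+O(1/T)$ if $j\in I$, and $\zeta_j/T=O(1/T)$ otherwise. So, after a cutoff, the family is asymptotic to a sum of elementary families with the stated limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: small}]
Define the Whitney type forms
\[
W_I=\frac1T\sum_{i\in I}\epsilon(i,I)\,\tilde\tau_i\,\zeta_{I\setminus i},\qquad W_\emptyset=0 .
\]
Since $d\tilde\tau_i=\partial_s\zeta_i$ and $d\zeta_i=s'\Theta_i$, differentiation gives
\begin{equation}\label{eq: dW}
dW_I=\frac1T\,\partial_s\zeta_I-s'\sum_{i\in I}\epsilon(i,I)\,W_{I\setminus i}\wedge\Theta_i .
\end{equation}
Let $a$ be a harmonic form on $Y_I$. Using the tubular neighborhood, extend it to a smooth form on $\cX$ that is closed near $\bigcap_{i\in I}{\rm supp}\,\chi_i$.

We have $\tilde\tau_i/T=x_i+O(1/T)$, and $x_i$ vanishes on $\sigma_{I'}$ unless $i\in I'$. Lemma \ref{lem: log} and (\ref{eq: b}) therefore give
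\begin{equation}\label{eq: W}
T^{-k/2}W_I\wedge a\to b_I\wedge a\in\cH_I .
\end{equation}
This step does not use that $a$ is closed, so it applies also to the last sum in (\ref{eq: dW}). For the first term of (\ref{eq: dW}), note that $\xi_I=\epsilon(j,I\cup j)\,b_{I\cup j}$ on $\sigma_{I\cup j}\times\bT_{I\cup j}$. All our expressions are polynomials in $s,s'$, so limits can be taken coefficient by coefficient. We obtain
\begin{multline}\label{eq: dWlim}
T^{1/2}\,d\bigl(T^{-k/2}W_I\wedge a\bigr)\to\sum_{j\notin I}\epsilon(j,I\cup j)\,\partial_sb_{I\cup j}\wedge a|_{Y_{I\cup j}}\\
-s'\sum_{i\in I}\epsilon(i,I)\,b_{I\setminus i}\wedge(\Theta_i\wedge a)|_{Y_{I\setminus i}},
\end{multline}
where the last sum is absent if $k=0$. The form $(\Theta_i\wedge a)|_{Y_{I\setminus i}}$ is closed and represents $2\pi$ times the Gysin image of $[a]$.

Take the coefficient of $s^p(s')^q$ in (\ref{eq: W}) and (\ref{eq: dWlim}), and pass from $b_I^{p,q}$ to $e_I^{p,q}$. The factors $p+1$ and $2\pi$ become $\sqrt{2\pi(p+1)}$ and $\sqrt{2\pi q}$. Thus for every $\alpha\in\cA$ we have forms $\alpha_t\to\alpha$ such that $T^{1/2}d\alpha_t$ converges strongly, and the orthogonal projection of its limit onto $\cA$ is $\sqrt{2\pi}\,\fd\alpha$.

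In Proposition \ref{prop: conv}, choose $M>0$ so small that $\Pi_0$ is the projection onto $\cA$. Then $\alpha\mapsto\Pi_t\alpha_t$ is a graded, asymptotically isometric isomorphism from $\cA$ onto the range of $\Pi_t$. Since $\Pi_t$ commutes with $d$,
\[
\langle T^{1/2}d\,\Pi_t\alpha_t,\Pi_t\beta_t\rangle=\langle T^{1/2}d\alpha_t,\Pi_t\beta_t\rangle\to\sqrt{2\pi}\,\langle\fd\alpha,\beta\rangle,\qquad\alpha,\beta\in\cA .
\]
So the matrix of $T(D^\ve_t)^2$ on the range of $\Pi_t$ converges to that of $2\pi(\fd\fd^*+\fd^*\fd)$. By (\ref{eq: steen}), the two kernels have the same dimension in each degree. Hence the positive eigenvalues of the first converge to the positive eigenvalues of the second.
\end{proof}

\begin{remark}\label{rem: sharp}
Let $X_0$ consist of two curves meeting at one node, and use the metric $\omega^\ve_t$. Then $N_0=1$. Let $u$ be the normalized eigenfunction for the simple eigenvalue $\lambda=\lambda_1^0$, and let $v=\lambda^{-1/2}du$. In this situation $\mathsf Cv$ is coexact, and (\ref{eq: first}) reads
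\[
\frac{d}{ds}\frac1\lambda=2\int\vfi\,(|v|^2-|u|^2).
\]
By the proof above, $|u|^2d{\rm vol}$ concentrates at the two vertices of the edge $\sigma_{\{1,2\}}$, while $|v|^2d{\rm vol}$ becomes uniformly distributed along it. Take $\vfi=\phi(x_1)$, with $\phi\in C_c^\infty(0,1)$, $0\leq\phi\leq1$ and $\int\phi$ close to $1$. The derivative is then close to $2\osc\vfi$. So the constant in (\ref{tag: a}) is optimal.
\end{remark}

\section{Degenerations with arbitrary singularities}
\label{s: 5}

Let $S$ be a smooth algebraic curve, and let $t$ be a local coordinate at a point $0\in S$. Let $\mathcal Y\subset\mathbb P^N\times S$ be a closed subvariety, flat over $S$, whose fibers $X_t$ are smooth of dimension $n\geq1$ for small $t\neq0$. We assume nothing about the central fiber. Write $\omega_{FS}=dd^c\log|Z|$, where $Z$ denotes the homogeneous coordinates.

\begin{definition}
An \emph{algebraic potential} is a function
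\[
\psi=\frac1{2r}\log\frac{\sum_a|P_a|^2}{|Z|^{2r}},
\]
where the $P_a$ are finitely many homogeneous polynomials of degree $r$ in $Z$. Their coefficients are rational functions on $S$, and they have no common zero on $X_t$ for small $t\neq0$. A family of smooth real functions $\vfi_t$ on $X_t$ is \emph{asymptotically algebraic} if for each $\delta>0$ there is an algebraic potential $\psi$ with
\[
\limsup_{t\to0}\ T^{-1}\osc_{X_t}(\vfi_t-\psi)\leq\delta .
\]
\end{definition}

This is an elementary way of saying that $\vfi_t/T$ converges uniformly to a continuous semipositive non-archimedean potential.

\begin{theorem}\label{th: general}
Let $\omega_t=\omega_{FS}+dd^c\vfi_t$ be K\"ahler forms on the fibers $X_t$.

\noindent(a) Inequality (\ref{tag: d}) holds for all $m$ and all small $t\neq0$, with a constant $C$ that does not depend on the $\vfi_t$.

\noindent(b) If $(\vfi_t)$ is asymptotically algebraic, then the limits
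\[
g^m_j=\lim_{t\to0}\frac1{T\lambda^m_j(\omega_t)}\in[0,\infty)
\]
exist, and $g^m_j\to0$ as $j\to\infty$. For two such families $(\vfi_t)$ and $(\vfi'_t)$, the limits differ by at most $2\liminf T^{-1}\osc(\vfi_t-\vfi_t')$.

\noindent(c) If $\osc(\vfi_t-\psi)=o(T)$ for one algebraic potential $\psi$, then only finitely many $g^m_j$ are nonzero. This applies in particular to $\omega_t=\omega_{FS}$.
\end{theorem}

\begin{proof}
Fix an algebraic potential $\psi$. After clearing denominators, the $P_a$ generate an ideal that is trivial on the fibers near, but different from, the central one. Blow up this ideal and resolve singularities. Then apply the semistable reduction theorem \cite[Ch. II]{KKMS}. After a base change $t=u^e$ we obtain a smooth $\cX$ with reduced simple normal crossing central fiber. It is obtained from the pullback of $\mathcal Y$ by blowing up ideals that are trivial off the central fiber. The base change only multiplies $T$ by a constant.

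Some divisor supported on the central fiber of $\cX$ is ample relative to the pullback of $\mathcal Y$. Add a small multiple of a suitable curvature form of this divisor to $\omega_{FS}+\ii\,du\wedge d\bar u$. This gives a K\"ahler form $\Omega$ near the central fiber, with
\[
\Omega|_{X_t}=\omega_{FS}+dd^c\chi ,
\]
where $\chi$ is a linear combination of the $\tau_i$ plus a smooth function. The function $\psi$ has the same form, because its ideal is invertible on $\cX$. For the same reason, $\omega_{FS}+dd^c\psi$ extends to a smooth semipositive form $\vartheta$ on $\cX$. In particular
\[
\osc_{X_t}\chi+\osc_{X_t}\psi\leq C_\psi T .
\]

(a) Take $\psi=0$. By Theorem \ref{th: small}, $1/\lambda^m_1(X_t,\Omega)=O(T)$. Now apply Theorem \ref{th: lip} to the potential $\vfi_t-\chi$.

(b) Choose $\psi$ for a given $\delta>0$. For $0<\kappa<1$ the form $\Omega_\kappa=(1-\kappa)\vartheta+\kappa\Omega$ is K\"ahler near the central fiber. By Theorem \ref{th: small}, the numbers $1/(T\lambda^m_j(X_t,\Omega_\kappa))$ have finite limits, and these vanish for $j>N_m$. By Theorem \ref{th: lip},
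\begin{equation}\label{eq: final}
\limsup_{t\to0}\ \sup_j\Bigl|\frac1{T\lambda^m_j(\omega_t)}-\frac1{T\lambda^m_j(X_t,\Omega_\kappa)}\Bigr|\leq2\delta+2\kappa C_\psi .
\end{equation}
The right-hand side can be made arbitrarily small by choosing first $\delta$ and then $\kappa$. So the limits $g^m_j$ exist, and they are uniform limits of finitely supported sequences. The last assertion of (b) is immediate from Theorem \ref{th: lip}.

(c) Here (\ref{eq: final}) holds with $\delta=0$ on one fixed model. Since $N_m$ does not depend on $\kappa$, letting $\kappa\to0$ gives $g^m_j=0$ for $j>N_m$.
\end{proof}

\begin{remark}
(a) The order $T$ in (\ref{tag: d}) is optimal, by Theorem \ref{th: small}. In part (b), infinitely many $g^m_j$ may be nonzero. For the flat metrics of unit area on the curves $\bC^*/t^{\bZ}$, the rescaled eigenvalues on functions converge to the numbers $(2\pi)^3l^2$, $l\in\bZ$. This is the spectrum of a circle.

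(b) Suppose that the $X_t$ are Calabi--Yau manifolds approaching a large complex structure limit, and that $\omega_t$ is Ricci-flat. Li \cite{Li1} proved that $\osc\vfi_t=O(T)$. By Theorem \ref{th: general}(a), the positive Hodge spectrum of the collapsing metrics $\omega_t/T$ is bounded away from zero, uniformly in $t$ and in every degree. By part (b), the entire spectrum converges whenever the potentials $\vfi_t/T$ converge uniformly to the non-archimedean Calabi--Yau potential of \cite{BFJ}. This convergence of potentials is the subject of \cite{Li2}. We do not identify the limit with the spectrum of an operator on the limit space.
\end{remark}

\end{document}
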